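\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assum}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Quenched and annealed large deviations for RWRE]
{A dichotomy for quenched and annealed large deviations of
random walk in random environment with holding times}
\author{Claude}
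\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the quenched and annealed costs of a large deviation for a
uniformly elliptic random walk in an i.i.d.\ random environment with holding
times on $\Z^d$, $d\ge5$. The disorder is not assumed to be small. We show that
the Laplace transform of the first passage time to a distant half-space, divided
by its mean, either decays exponentially or converges in $L^p$ to a strictly
positive limit. Hence equality of the quenched and annealed Lyapunov exponents
forces weak disorder, and we deduce that it also forces a quenched central limit
theorem for the conditioned walk. For walks without holding times, we obtain
that the two rate functions agree at a velocity outside the flat part if and
only if the corresponding tilted kernel has a stationary positive harmonic
function.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the relation between quenched and annealed large deviations
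for random walk in random environment (RWRE). Zerner~\cite{Zer98} and
Varadhan~\cite{Var03} proved the basic large deviation principles, and
Fukushima and Kubota~\cite{FK14} proved the quenched one in the presence of
random holding times. The quenched cost of a deviation is at least the annealed
cost, and one would like to know when they are equal and what equality says about
the walk. For $d\ge4$, equality has been established in perturbative regimes by
second moment computations~\cite{Flu08,Zyg09,Yil11a,IV12,BMRS23}. These give
much more than equality of exponential rates: the quenched and annealed
quantities are comparable, and the conditioned walk is diffusive~\cite{IV12}.
We show that, for $d\ge5$, the stronger conclusions follow from equality of the
rates alone, at any strength of the disorder.

The model is that of~\cite{FK14}. Each site $x\in\Z^d$ carries a probability
vector $\omega(x,\cdot)$ on the unit vectors and a probability measure $\sigma_x$
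on $(0,\infty)$. The pairs $(\omega(x,\cdot),\sigma_x)$ are i.i.d.\ under $\PP$,
and $T_x$ denotes the shift of the environment by $x$. At each visit to $x$, the
walk $(Z_s)_{s\ge0}$ waits for an independent time with law $\sigma_x$ and then
jumps to $x+e$ with probability $\omega(x,e)$. We write
$\tilde E_{\omega,\sigma}$ for the quenched expectation when $Z_0=0$. Fix
$\lambda>0$ and put
\[
 V_\lambda(x):=-\log\int_0^\infty e^{-\lambda s}\sigma_x(ds),\qquad
 w_x(e):=\omega(x,e)e^{-V_\lambda(x)} .
\]

\begin{assum}\label{assum}
There is $\kappa_0>0$ such that, almost surely, $\omega(0,e)\ge\kappa_0$ for all
$e$ and $\kappa_0\le V_\lambda(0)\le1/\kappa_0$.
\end{assum}

This covers every uniformly elliptic RWRE, nestling or not, and also the simple
random walk in an i.i.d.\ potential bounded away from $0$ and $\infty$.

Fix $\ell\in\R^d$ with $\max_i|\ell_i|=1$. For $t>0$ let
$H_t:=\inf\{s\ge0;\ \ell\cdot Z_s\ge t\}$ and
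\[
 e_\lambda(t):=\tilde E_{\omega,\sigma}
 \bigl[e^{-\lambda H_t}\one_{\{H_t<\infty\}}\bigr],\qquad
 W_t:=\frac{e_\lambda(t)}{\EE[e_\lambda(t)]}.
\]
The annealed Lyapunov exponent is
$\beta:=-\lim_{t\to\infty}t^{-1}\log\EE[e_\lambda(t)]$, see
Lemma~\ref{lem:beta}. The quenched exponent
$-\lim_{t\to\infty}t^{-1}\log e_\lambda(t)$ equals
$\inf\{\alpha_\lambda(x);\ \ell\cdot x\ge1\}$, where $\alpha_\lambda$ is the
function whose Legendre transform is the rate function in~\cite{FK14}; see
Section~3 there. Our main result is the following dichotomy.

\begin{theorem}\label{thm:main}
Let $d\ge5$. Exactly one of the following holds.
\begin{itemize}
\item[(WD)] As $t\to\infty$, $W_t$ converges in $L^p(\PP)$ for every
$1\le p<1+\frac2{d-1}$, and the limit is almost surely positive.
\item[(VSD)] Almost surely, $\limsup_{t\to\infty}t^{-1}\log W_t<0$.
\end{itemize}
Moreover, {\rm(WD)} holds if and only if there is an almost surely positive
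$\varphi\in L^1(\PP)$ with
\begin{equation}\label{eq:harm}
 \varphi=\sum_{|e|=1}w_0(e)\,e^{\beta\ell\cdot e}\,\varphi\circ T_e .
\end{equation}
\end{theorem}

The labels stand for weak disorder and very strong disorder. In particular, the
quenched and annealed exponents coincide if and only if (WD) holds. There is no
intermediate regime in which $W_t$ tends to zero subexponentially, not even on
the boundary of the region where the exponents coincide.

\begin{theorem}\label{thm:clt}
Let $d\ge5$. There are $v\in\R^{1+d}$ and a centered Gaussian law $\cN$ on
$\R^{1+d}$ with the following property. Put
$\xi_t:=t^{-1/2}((H_t,Z_{H_t})-tv)$. If the quenched and annealed exponents
coincide, then for every bounded continuous $\Phi$,
\[
 \frac{\tilde E_{\omega,\sigma}
 [e^{-\lambda H_t}\Phi(\xi_t)\one_{\{H_t<\infty\}}]}{e_\lambda(t)}
 \longrightarrow\int\Phi\,d\cN\qquad\text{in $\PP$-probability.}
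\]
The same $v$ and $\cN$ appear in the annealed central limit theorem.
\end{theorem}

Finally consider the ordinary RWRE $(X_n)_{n\ge0}$, with $\omega$ i.i.d.\ and
uniformly elliptic. By~\cite{Var03}, $X_n/n$ satisfies quenched and annealed
large deviation principles with deterministic convex rate functions $I_q\ge I_a$.
Their Legendre transforms $\Lambda_q\le\Lambda_a$ are the limiting logarithmic
moment generating functions. Let
\[
 \lambda_*:=\inf_{\theta\in\R^d}\log\esssup\sum_{|e|=1}\omega(0,e)e^{\theta\cdot e}.
\]
Varadhan's formula for $I_a(0)$ says that $\lambda_*=\min\Lambda_a$. So the next
result excludes only the minimizers of $\Lambda_a$, which correspond to the flat
part of $I_a$ attached to the origin.

\begin{theorem}\label{thm:rate}
Let $d\ge5$ and $\Lambda_a(\theta)>\lambda_*$. Then $x:=\nabla\Lambda_a(\theta)$
exists, and the following are equivalent:
\begin{enumerate}
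\item $I_q(x)=I_a(x)$;
\item $\Lambda_q(\theta)=\Lambda_a(\theta)$;
\item there is an almost surely positive $\varphi\in L^1(\PP)$ with
$\varphi=\sum_{e}\omega(0,e)e^{\theta\cdot e-\Lambda_a(\theta)}\varphi\circ T_e$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:four}
We also prove Theorems~\ref{thm:main} and~\ref{thm:clt} for $d=4$ under the
additional hypothesis $\limsup_{t}t^{-1}\log\EE[W_t^3]>0$. We do not settle the
remaining case in $d=4$. For $d\le3$ the two costs are expected to differ for
nondegenerate disorder, see~\cite{YZ10,Zyg13}.
\end{remark}

\subsection{Comments on the proof}
For directed polymers, the equivalence of strong and very strong disorder was a
long-standing conjecture, recently proved by Junk and Lacoin~\cite{JL24,JL25}.
Theorem~\ref{thm:main} is the counterpart of their result for a static
environment. Their work uses the martingale structure of the partition function,
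and at the critical temperature it uses that the critical point lies strictly
beyond the $L^2$ threshold. Here the walk returns to sites it has visited, so
$W_t$ is not a martingale. There is also no parameter in which the model is known
to be monotone, and no formula for the $L^2$ threshold. We therefore argue
differently.

From~\cite{Jun22,JL24} we take the idea of studying the tail exponent $p_*$ of
the largest point-to-point weight, and the observation that high values of such
weights can be concatenated. The main new step is
Proposition~\ref{prop:key}. A site whose weight is $r^{-1}$ has a chance of
roughly $r^{-p_*}$ to produce a weight of order one within distance $O(\log r)$,
and well separated sites have independent chances. Since large weights are rare,
there cannot be many such sites. It follows that the sum of the $p$-th powers of
\emph{all} point-to-point weights is finite for every $p>p_*$, with a nearly
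optimal moment bound.

This one estimate is used in three ways. If $p_*<1+2/(d-1)$, it combines with the
fractional moment criterion of Comets and Vargas~\cite{CV06} to give (VSD). If
$p_*$ is larger but less than $2$, it controls a square function and gives (WD).
If $2\le p_*<\infty$, it gives a weak polynomial bound on moments, which
Lemma~\ref{lem:boot} improves to summability. That lemma takes the place of any
information on the $L^2$ threshold. It rests on a decomposition around a cut, in
the spirit of the one used for pinning models in~\cite{DGLT09}.

The annealed renewal structure of Section~\ref{sec:annealed} is familiar in
special cases~\cite{Flu08,IV08,Yil10}. We include a short proof based on the
regeneration argument of~\cite{SZ99}. The passage from weak disorder to the
central limit theorem follows the idea of Comets and Yoshida~\cite{CY06}. That a
harmonic function as in~\eqref{eq:harm} implies equality is also well known,
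see~\cite{Yil11b,RASY17}; the new implication is the converse.

\subsection{Notation}
We write $|x|$ for the $l^1$-norm and put $D:=d-1$. The \emph{height} of $x$ is
$h(x):=\ell\cdot x$, so one step changes the height by at most $1$. Let $e_*$ be
a unit vector with $h(e_*)=1$. The $n$-th \emph{layer} is
$L_n:=\{x\in\Z^d;\ n\le h(x)<n+1\}$, and $\cF_n$ is generated by the environment
at heights less than $n$. We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if
also $g\lesssim f$. Constants may depend on the law of the environment, on
$\lambda$ and $\ell$, and on the exponents under consideration.

\section{Annealed Lyapunov exponent}\label{sec:annealed}

Except where holding times are mentioned, we use only that the vectors $w_x$ are
i.i.d.\ and that, for some $\kappa>0$,
\begin{equation}\label{eq:A}
 w_x(e)\ge\kappa,\qquad \sum_{|e|=1}w_x(e)\le\rho<1 .
\end{equation}
The weight of a nearest neighbor path $\gamma=(\gamma_0,\dots,\gamma_n)$ is
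$w(\gamma):=\prod_{i<n}w_{\gamma_i}(\gamma_{i+1}-\gamma_i)$. The paths of length
$n$ from a given point have total weight at most $\rho^n$. A path \emph{enters
level $t$} if its last point is its first point of height at least $t$. Thus
$e_\lambda(t)$ is the total weight of the paths from $0$ which enter level $t$.
In particular it is nonincreasing in $t$.

A path is a \emph{bridge} if $h(\gamma_0)\le h(\gamma_i)<h(\gamma_n)$ for all
$i<n$. Paths of length zero are bridges, and a concatenation of bridges is a
bridge. Fix for the moment $s\ge0$, and define the tilted weight
$w_s(\gamma):=e^{sh(\gamma_n-\gamma_0)}w(\gamma)$. Let $g(a,y)$ be the total
tilted weight of all paths from $a$ to $y$, and $B(a,y)$ that of the bridges.
Note that $B(a,y)$ depends only on sites with heights in $[h(a),h(y))$.

The following majorant restores independence. Put
\[
 \Pi(a,y):=\{x;\ h(a)+1<h(x)<h(y)-1\},
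\]
and let $\Gamma(a,y)$ be the supremum of $g(a,y)$ over all choices of weights
satisfying~\eqref{eq:A} at the sites outside $\Pi(a,y)$. It depends only on the
sites in $\Pi(a,y)$, and $B\le g\le\Gamma$.

\begin{lemma}\label{lem:gamma}
\begin{enumerate}
\item $\Gamma(a,y)\lesssim e^{sh(y-a)}\rho^{|y-a|}$.
\item If $h(a)\le n$ and $h(y)\ge n+1$, then
$\Gamma(a,y)\le\sum_{z\in L_n}\Gamma(a,z)\Gamma(z,y)$.
\item Changing the weights at one site $x\in\Pi(a,y)$ changes $\Gamma(a,y)$ by at
most $\Gamma(a,x)\Gamma(x,y)$.
\item If $h(y)\ge h(a)$, then
\[
 \Gamma(a,y)\lesssim\sum_{a',y'}\rho^{|a'-a|}B(a',y')\rho^{|y-y'|},
\]
where the sum is over $|h(a'-a)|\le2$ and $|h(y'-y)|\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path from $a$ to $y$ has length at least $|y-a|$, which gives (1). For the
other parts, consider any environment which agrees with the given one on
$\Pi(a,y)$. In (2), every path visits $L_n$; we split it at its first visit $z$
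and note that $\Pi(a,z),\Pi(z,y)\subset\Pi(a,y)$. In (3), only paths through $x$
are affected. Before and after the change their total tilted weight is at most
$g(a,x)g(x,y)\le\Gamma(a,x)\Gamma(x,y)$, and the last product does not depend on
the site $x$.

If $h(y-a)\le2$, then (4) follows from (1) by taking $a'=y'=a$. Otherwise let $y'$
be the first point of the path with height at least $h(y)-1$, and let $a'$ be the
last point before it with height at most $h(a)+1$. The part from $a'$ to $y'$ is
a bridge. Its weight involves only one site outside $\Pi(a,y)$, namely $a'$, once.
So it is at most $\kappa^{-1}$ times its weight in the given environment. The
other two parts are bounded as in (1).
\end{proof}

Let $\psi_0(t)$ be the mean total (untilted) weight of the bridges from $0$ which
enter level $t$.

\begin{lemma}\label{lem:beta}
There is $\beta\in(0,\infty)$ such that
$\psi_0(t)\asymp\EE[e_\lambda(t)]\asymp e^{-\beta t}$ for $t>0$. For $s=\beta$ and
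$n\ge0$,
\begin{equation}\label{eq:layer}
 \sum_{y\in L_n}\EE[B(0,y)]\asymp\sum_{y\in L_n}\EE[\Gamma(0,y)]\asymp1 .
\end{equation}
\end{lemma}

\begin{proof}
Take $s=0$, and call the two sums $b_n$ and $G_n$. The function $\psi_0$ is
nonincreasing. Concatenated bridges use disjoint slabs, so
$\psi_0(t+t')\ge\psi_0(t)\psi_0(t')$. Appending the step $e_*$ shows that
$\psi_0(t+1)\ge\kappa\psi_0(t)$ and $\psi_0(n+1)\ge\kappa b_n$. Also
$\psi_0(n)\le b_n\le G_n$. Together with Lemma~\ref{lem:gamma}-(4), these give
$\psi_0(n)\asymp b_n\asymp G_n$. By Lemma~\ref{lem:gamma}-(2) and independence,
$G_{m+n}\le G_m(G_{n-1}+G_n)\lesssim G_mG_n$. Hence
\[
 \psi_0(m)\psi_0(n)\le\psi_0(m+n)\lesssim\psi_0(m)\psi_0(n),
\]
and Fekete's lemma gives $\psi_0(n)\asymp e^{-\beta n}$. We have
$\beta\in(0,\infty)$ because $\kappa^n\le\psi_0(n)\lesssim\rho^n$. Finally
$\psi_0(t)\le\EE[e_\lambda(t)]\le G_{\lfloor t\rfloor}$.
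\end{proof}

From now on $s=\beta$, and we put $u(y):=\EE[\Gamma(0,y)]$ and
$\psi(t):=e^{\beta t}\psi_0(t)\asymp1$. The sum of $u$ over any layer is bounded.
By Lemma~\ref{lem:gamma}-(1), the sites of negative height contribute a bounded
amount to $\sum_y\Gamma(0,y)^p$ for every $p>0$, and we shall ignore them when
convenient.

A time $i$ is a \emph{cut time} of a path if
$h(\gamma_j)<h(\gamma_i)\le h(\gamma_{j'})$ for all $j<i\le j'$. The cut times
split a bridge uniquely into \emph{irreducible} bridges, which use disjoint slabs.
So $f(\gamma):=\EE[w_\beta(\gamma)]$ is multiplicative over the pieces. By
\eqref{eq:layer}, $\sum_y\EE[B(0,y)]e^{-\varepsilon h(y)}$ is finite for
$\varepsilon>0$ and infinite for $\varepsilon=0$. Summing a geometric series, we
find that $f$ is a probability measure on the irreducible bridges from $0$. Let
$\hat P$ be the law of the infinite path obtained by concatenating independent
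bridges with law $f$, and let $0=Y_0,Y_1,\dots$ be its positions at the cut
times. Then
\begin{equation}\label{eq:green}
 \EE[B(0,y)]=\sum_{j\ge0}\hat P(Y_j=y).
\end{equation}

\begin{proposition}\label{prop:renewal}
The length of an irreducible bridge has an exponential moment under $f$. Moreover,
\begin{equation}\label{eq:local}
 u(y)\lesssim(1+|y|)^{-D/2}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:layer} and \eqref{eq:green}, the expected number of cut times below
height $N$ is of order $N$. Hence $h(Y_1)$ has finite mean, and by the law of
large numbers the number of these cut times is almost surely asymptotic to a
positive multiple of $N$.

Let $\gamma$ be a bridge from $0$ to $y$. The probability that the infinite path
begins with $\gamma$ and never afterwards drops below height $h(y)$ is
$f(\gamma)$. For $r\ge0$, let $E_r$ be the event that it begins with $\gamma$,
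then reaches height $h(y)+r$, and subsequently drops below $h(y)$. We claim that
\begin{equation}\label{eq:back}
 \hat P(E_r)\lesssim\rho^{r/2}f(\gamma).
\end{equation}
Consider a finite bridge from $0$ to $y'$ in which $E_r$ has occurred, and let $z$
be the point at which the drop occurs. The parts from $y$ to $z$ have total tilted
weight at most $C\rho^{\max(r,|z-y|)}$. The parts from $z$ to $y'$ have total
tilted weight at most $\Gamma(z,y')$, which is independent of $w(\gamma)$. Summing
over $z$ and over $h(y')<N$, we see that the expected number of cut times below
height $N$ and after the occurrence of $E_r$ is at most $C\rho^{r/2}f(\gamma)N$.
Fatou's lemma gives \eqref{eq:back}.

Put $t_1:=1$. Given $t_j$, run the path until it enters level $t_j$, at a point
$y_j$. If it never drops below $h(y_j)$ afterwards, we have found a cut time. If it
does, we say that the attempt fails, and let $t_{j+1}$ be $1$ plus the maximal
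height reached before the drop. Condition on the path up to $y_j$. By
\eqref{eq:back}, the attempt fails with probability at most $1-c$, and it fails
with $t_{j+1}-t_j\ge r+2$ with probability at most $C\rho^{r/2}$. For small
$\varepsilon>0$, the conditional expectation of
$e^{\varepsilon(t_{j+1}-t_j)}\one_{\{\text{failure}\}}$ is therefore at most
$1-c/2$. So $h(Y_1)$ has an exponential moment. So does the length, since the
bridges of length at least $n$ and height at most $\varepsilon n$ have total
tilted weight at most $Ce^{\beta\varepsilon n}\rho^n$.

The bridges with steps $(e_*)$ and $(e_*,-e_*,e_*,e_*)$ are irreducible, and
$(e_*,e,e_*,e_*)$ is a bridge for every $e$. Hence the support of $Y_1$ generates
$\Z^d$ and lies in no affine hyperplane. The local limit theorem gives
$\sup_y\hat P(Y_j=y)\lesssim j^{-d/2}$. Let $\mathbf m\ne0$ be the mean of $Y_1$.
If $Y_j=y$, then one of the two halves of the sum deviates from its mean by at
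least $|y-j\mathbf m|/2$. Thus
\[
 \hat P(Y_j=y)\lesssim j^{-d/2}
 \exp\bigl\{-c\min\bigl(|y-j\mathbf m|,\,|y-j\mathbf m|^2/j\bigr)\bigr\}.
\]
Summing over $j$ bounds \eqref{eq:green} by $C(1+|y|)^{-D/2}$, and
Lemma~\ref{lem:gamma}-(4) gives \eqref{eq:local}.
\end{proof}

\section{Tail exponent}\label{sec:tail}

For $r>1$, define
\[
 F(r):=\PP\bigl(B(0,y)>r\text{ for some }y\bigr),\qquad
 p_*:=\inf_{r>1}\frac{-\log F(r)}{\log r}.
\]
By definition $F(r)\le r^{-p_*}$, and $p_*=\infty$ if and only if $B\le1$ almost
surely.

\begin{lemma}\label{lem:F}
We have $F(rr')\ge F(r)F(r')$ and $p_*\ge1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gamma}-(1), only finitely many $y$ below a given height can
satisfy $B(0,y)>r$. Let $Y$ be such a point of minimal height, if there is one,
with ties broken by a fixed rule. The event $\{Y=y\}$ depends only on heights less
than $h(y)$, so it is independent of $B(y,\cdot)$. Since
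$B(0,z)\ge B(0,y)B(y,z)$, the first claim follows. For the same reason, and since
$\psi\asymp1$,
\[
 1\gtrsim\sum_{z\in L_N}\EE[B(0,z)]\gtrsim r\,\PP(Y\text{ exists and }h(Y)<N).
\]
Hence $F(r)\le C/r$. Then $F(r)^j\le F(r^j)\le Cr^{-j}$ for all $j$, so
$F(r)\le1/r$.
\end{proof}

The next proposition is the key to the paper.

\begin{proposition}\label{prop:key}
Suppose that $p_*<\infty$. If $p>p_*$ and $0<q<p_*/p$, then
\[
 \EE\Bigl[\Bigl(\sum_{y\in\Z^d}\Gamma(0,y)^p\Bigr)^q\Bigr]<\infty .
\]
\end{proposition}

\begin{proof}
Fix $p_1\in(p_*,p)$, and choose $r_0>1$ with $F(r_0)>r_0^{-p_1}$. By monotone
convergence there is an integer $R$ such that, with probability at least
$r_0^{-p_1}$, the bridges of length at most $R$ from $0$ to some point have total
tilted weight greater than $r_0$. For $j\ge1$, let $E_j(x)$ be the event that the
bridges of length at most $jR$ from $x$ to some point have total tilted weight
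greater than $r_0^j$. Concatenating as in Lemma~\ref{lem:F}, we obtain
\[
 \PP(E_j(x))\ge\pi_j:=r_0^{-jp_1}.
\]
This event depends only on sites within distance $jR$ of $x$ whose height is at
least $h(x)$.

Let $r>1$ and $\cY_j:=\{y;\ B(0,y)\ge\kappa^{-1}r\,r_0^{-j}\}$. Call $y\in\cY_j$
\emph{successful} if $E_j(y+e_*)$ occurs. If some point is successful, then
$B(0,z)>r$ for some $z$.

Partition $\Z^d$ into classes according to the coordinates modulo $2jR+1$ and the
index of the layer modulo $jR+3$. There are at most $Cj^{d+1}$ classes. Fix a class
$\mathcal C$ and a layer $L_n$ which meets it. The set
$\cY_j\cap\mathcal C\cap L_n$ is finite and $\cF_{n+1}$-measurable. The events
$E_j(y+e_*)$, $y\in\mathcal C\cap L_n$, are independent of each other and of
$\cF_{n+1}$, and they are $\cF_{n+jR+3}$-measurable. Conditioning successively on
the layers which meet $\mathcal C$, and using Fatou's lemma, we get
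\[
 \EE\Bigl[(1-\pi_j)^{-\#(\cY_j\cap\mathcal C)}
 \one_{\{\text{no point of $\cY_j\cap\mathcal C$ is successful}\}}\Bigr]\le1 .
\]
Consequently
\[
 \PP\Bigl(\sup_zB(0,z)\le r,\ \
 \#(\cY_j\cap\mathcal C)\ge\pi_j^{-1}(j+p_*\log r)\Bigr)\le e^{-j}r^{-p_*}.
\]
Sum over $\mathcal C$ and $j$, and recall that $F(r)\le r^{-p_*}$. Outside an event
of probability at most $Cr^{-p_*}$, we then have $\sup_zB(0,z)\le r$ and
\[
 \#\cY_j\lesssim j^{d+1}r_0^{jp_1}(j+\log r)\qquad\text{for all }j\ge1 .
\]
In that case, since $p>p_1$,
\[
 \sum_yB(0,y)^p\lesssim\sum_{j\ge1}\#\cY_j\,(r\,r_0^{-j})^p\lesssim r^p(1+\log r).
\]
This holds for every $r>1$, so $\sum_yB(0,y)^p$ has a finite $q$-th moment. By
Lemma~\ref{lem:gamma}-(4) and H\"older's inequality,
\begin{equation}\label{eq:transfer}
 \sum_y\Gamma(0,y)^p\lesssim\sum_a\rho^{|a|}\sum_yB(a,y)^p .
\end{equation}
As $q<1$, the proposition follows from subadditivity of $t\mapsto t^q$ and
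stationarity.
\end{proof}

For $p>0$, we write
\[
 A_n(p):=\sum_{y\in L_n}\EE[\Gamma(0,y)^p],\qquad
 S_N(p):=\sum_{0\le n<N}A_n(p).
\]

\begin{corollary}\label{cor:key}
Suppose that $p_*<\infty$, and let $\varepsilon>0$. Then
$S_N(p)\lesssim N^\varepsilon$ for all $p<p_*$ sufficiently close to $p_*$.
\end{corollary}

\begin{proof}
Take $p<p_*<p'$ and $q:=p/p'$. By Lemma~\ref{lem:gamma}-(1), the points with
$h(y)<N$ and $|y|>CN$ contribute a bounded amount to $S_N(p)$ if $C$ is large. For
the remaining points, H\"older's inequality gives
\[
 \sum_{|y|\le CN}\Gamma(0,y)^p\lesssim
 N^{d(1-q)}\Bigl(\sum_y\Gamma(0,y)^{p'}\Bigr)^q .
\]
Apply Proposition~\ref{prop:key}, with $p$ and $p'$ so close to $p_*$ that
$d(1-q)<\varepsilon$.
\end{proof}

\begin{proposition}\label{prop:vsd}
If $p_*<1+2/D$, then {\rm(VSD)} holds.
\end{proposition}

\begin{proof}
Let $p\ge1$. By \eqref{eq:green} and Chebyshev's inequality, $u$ gives mass at
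least $cN$ to a set of at most $CN^{1+D/2}$ points with heights in $[0,N)$, namely
a tube of width $C\sqrt N$ in the direction $\mathbf m$. Jensen's and H\"older's
inequalities give
\[
 S_N(p)\ge\sum_{0\le h(y)<N}u(y)^p\gtrsim N^{1-D(p-1)/2}.
\]
By Corollary~\ref{cor:key}, $p_*$ cannot lie in $(1,1+2/D)$. Hence $p_*=1$, and the
same corollary provides $p<1$ with $S_N(p)=o(N)$. So
$A_{n-1}(p)+A_n(p)<1$ for some $n\ge1$. Since $p<1$, Lemma~\ref{lem:gamma}-(2) and
independence give
\[
 A_{m+n}(p)\le A_m(p)\bigl(A_{n-1}(p)+A_n(p)\bigr)\qquad\text{for all }m\ge0 .
\]
Thus $A_m(p)$ decays exponentially. For $t\in[m,m+1)$ we have
$W_t^p\lesssim\sum_{y\in L_m}\Gamma(0,y)^p$, and the Borel--Cantelli lemma gives
(VSD).
\end{proof}

\section{Square function estimates}\label{sec:square}

The goal of this section is the following complement to
Proposition~\ref{prop:vsd}.

\begin{proposition}\label{prop:square}
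Suppose that $p_*\ge1+2/D$. Suppose also that $d\ge5$, or that $d=4$ and $p_*<3$.
Then
\begin{equation}\label{eq:square}
 \EE\Bigl[\Bigl(\sum_y\Gamma(0,y)^2\Bigr)^{p/2}\Bigr]<\infty
 \qquad\text{for every }p<1+2/D .
\end{equation}
\end{proposition}

We need two lemmas. The first turns a weak bound on $S_N(p)$ into summability.

\begin{lemma}\label{lem:boot}
Let $p\in(1,2]$ be such that $\chi:=D(p-1)/2>1$, and put
$\nu:=\min(\chi-1,1)$. If $S_N(p)\lesssim N^{\delta}$ for some $\delta<\nu$, then
$\sup_NS_N(p)<\infty$.
\end{lemma}

\begin{proof}
Write $a(x):=\EE[\Gamma(0,x)^p]$, and drop $p$ from $A_n(p)$ and $S_N(p)$. Let
$k\ge0$, and let $\phi$ be a bounded nonnegative function on $L_k$. Expand
$\sum_{z\in L_k}\Gamma(0,z)\phi(z)$ in martingale differences, revealing the layers
in increasing order and the sites of each layer in any fixed order. The variable
$\Gamma(0,x)$ depends only on layers below that of $x$, and $\Gamma(x,z)$ only on
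layers above it. So by Lemma~\ref{lem:gamma}-(3), the difference at $x$ is bounded
by $\Gamma(0,x)\sum_zu(z-x)\phi(z)$. The inequality
$\EE|\sum_i\Delta_i|^p\le2\sum_i\EE|\Delta_i|^p$ for martingale
differences~\cite{vBE65} gives
\begin{equation}\label{eq:oneside}
 \EE\Bigl[\Bigl(\sum_{z\in L_k}\Gamma(0,z)\phi(z)\Bigr)^p\Bigr]\lesssim
 \sum_{0\le h(x)<k+1}a(x)\Bigl(\sum_{z\in L_k}u(z-x)\phi(z)\Bigr)^p .
\end{equation}
Here the term $x=0$ accounts for the mean, as $a(0)\ge1$. Revealing the layers in
decreasing order gives the mirror image of \eqref{eq:oneside} for
$\sum_z\phi(z)\Gamma(z,y)$.

Now let $y\in L_n$ and $0\le k<n$. The families $(\Gamma(0,z))_{z\in L_k}$ and
$(\Gamma(z,y))_{z\in L_k}$ are independent. We apply Lemma~\ref{lem:gamma}-(2),
then \eqref{eq:oneside} with $\phi(z)=\Gamma(z,y)$, and then its mirror image with
$\phi(z)=u(z-x)$. The result is
\[
 a(y)\lesssim\sum_{0\le h(x)<k+1}\ \sum_{k\le h(x')\le h(y)}
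 a(x)\,J_k(x,x')^p\,a(y-x'),
\]
where $J_k(x,x'):=\sum_{z\in L_k}u(z-x)u(x'-z)$. Let $x\in L_i$ and
$i\le k\le j$. By \eqref{eq:layer}, $\sum_{x'\in L_j}J_k(x,x')\lesssim1$. One of
$k-i$ and $j-k$ is at least $(j-i)/2$, so \eqref{eq:local} gives
$J_k(x,x')\lesssim(1+j-i)^{-D/2}$ for $x'\in L_j$. Hence
\[
 \sum_{x'\in L_j}J_k(x,x')^p\lesssim(1+j-i)^{-\chi}.
\]
We sum over $y\in L_n$ and average over $k\in\{0,\dots,n-1\}$. At most $1+j-i$
values of $k$ lie between $i$ and $j$. With the convention $A_{-1}=0$, we obtain
\[
 A_n\lesssim\frac1n\sum_{0\le i\le j\le n}
 A_i\,(1+j-i)^{1-\chi}\,(A_{n-j-1}+A_{n-j}).
\]
Summing over $N\le n<2N$ yields, for $N\ge2$,
\[
 S_{2N}-S_N\lesssim S_{2N}^2\,N^{-\nu}\log N\lesssim N^{2\delta-\nu}\log N .
\]
If $2\delta<\nu$, we sum over dyadic $N$ and are done. Otherwise
$S_N\lesssim N^{\delta'}$ for every $\delta'>2\delta-\nu$, so the gap $\nu-\delta$
can be multiplied by $3/2$. After finitely many repetitions we reach the first
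case.
\end{proof}

The second lemma treats the degenerate situation in which large weights never
occur.

\begin{lemma}\label{lem:inf}
If $d\ge4$ and $p_*=\infty$, then $\sup_NS_N(2)<\infty$.
\end{lemma}

\begin{proof}
Since $B\le1$, Lemma~\ref{lem:gamma} shows that $g(0,y)\le C$ for all $y$. It
follows that $\sum_ew_0(e)e^{\beta h(e)}\le1$ almost surely. Indeed, otherwise
there is $\varepsilon>0$ such that, for every $n$, the corresponding sum exceeds
$1+\varepsilon$ at all sites within distance $n$ of $0$ with positive probability.
On that event $g(0,y)\ge(1+\varepsilon)^n(2n+1)^{-d}$ for some $y$.

The tilted weights are thus the transition probabilities of a possibly killed
walk. Run two such walks from $0$, independently in the same environment, and let
$P$ be their annealed law. Let $I_n$ be the event that both enter level $n$, at the
same point. Appending $e_*$ to bridges shows that
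$\sum_{y\in L_{n-1}}\EE[B(0,y)^2]\lesssim P(I_n)$. By \eqref{eq:transfer}, it is
enough to prove that $\sum_nP(I_n)<\infty$.

Choose a unit vector $e\ne\pm e_*$ with $h(e)\ge0$. Consider two walks in
\emph{independent} environments, started at $x$ and $x+Re$. Since $\psi\asymp1$,
with probability at least $c>0$ both reach every level and neither goes below its
initial height. They intersect with probability at most $\sum_zu(z)u(z-Re)$. This
tends to $0$ as $R\to\infty$, because $\sum_zu(z)^2<\infty$ by \eqref{eq:layer},
\eqref{eq:local} and $D\ge3$. Fix $R$ such that it is less than $c/2$. Disjoint
paths have the same annealed probability in a common environment as in independent
ones.

Now condition on the two paths until they enter level $n$, and suppose that $I_n$
occurs with common point $y$. The environment at heights at least $n$ has not been
examined. At a cost of at most $\kappa^{3R}$ in probability, we force one walk to
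go to $x:=y+Re_*$ and the other to $x+Re$. By the previous paragraph, with
conditional probability at least $c':=c\kappa^{3R}/2$ no $I_m$ with $m\ge n+2R+2$
occurs. Therefore
\[
 c'\sum_nP(I_n)\le\sum_nP\bigl(I_n\text{ occurs and no $I_m$ with }
 m\ge n+2R+2\text{ does}\bigr)\le2R+2 .\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:square}]
We use repeatedly that $(\sum_y\Gamma(0,y)^2)^{p'/2}\le\sum_y\Gamma(0,y)^{p'}$ for
$p'\le2$. If $p_*<2$, take $p'\in(p_*,2)$. Then \eqref{eq:square} follows for every
$p<p_*$ from Proposition~\ref{prop:key} with $q=p/p'$. In the other cases it
suffices to find $p'\in[1+2/D,2]$ with $\sup_NS_N(p')<\infty$.

If $p_*=2$, then Corollary~\ref{cor:key} and Lemma~\ref{lem:boot} apply to every
$p'<2$ close to $2$, because $D\ge3$. If $p_*=\infty$, we use Lemma~\ref{lem:inf}.

Finally let $2<p_*<\infty$, and let $\varepsilon>0$ be small. Choose
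$p_1\in(2,p_*)$ with $S_N(p_1)\lesssim N^\varepsilon$, and put
$\vartheta:=(p_1-2)/(p_1-1)$. By H\"older's inequality and \eqref{eq:layer},
\[
 S_N(2)\le S_N(1)^\vartheta S_N(p_1)^{1-\vartheta}\lesssim N^{\vartheta+\varepsilon},
 \qquad \vartheta<\frac{p_*-2}{p_*-1}.
\]
For $p=2$, the exponent $\nu$ of Lemma~\ref{lem:boot} equals $1$ if $D\ge4$, and
$1/2$ if $D=3$. In both cases our hypothesis gives $(p_*-2)/(p_*-1)<\nu$. So the
lemma applies for small $\varepsilon$.
\end{proof}

\section{Limit theorems}\label{sec:limit}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:clt}. We attach
holding times to paths: given the path and the environment, they are independent,
and the law at $x$ is proportional to $e^{-\lambda s}\sigma_x(ds)$. (For general
weights satisfying \eqref{eq:A}, let all holding times be $1$.) Under $\hat P$, the
irreducible bridges together with their holding times are still i.i.d. Their
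duration $\tau$ has an exponential moment, by Proposition~\ref{prop:renewal} and
Assumption~\ref{assum}. Let $v:=\hat E[(\tau,Y_1)]/\hat E[h(Y_1)]$, and let $\cN$ be
the centered Gaussian law with covariance
\[
 \mathrm{Cov}\bigl((\tau,Y_1)-h(Y_1)v\bigr)\big/\hat E[h(Y_1)] .
\]

Let $\Phi$ be bounded and Lipschitz, and write $\cN(\Phi):=\int\Phi\,d\cN$. Put
\[
 \cW_t(\Phi):=e^{\beta t}\tilde E_{\omega,\sigma}
 \bigl[e^{-\lambda H_t}\Phi(\xi_t)\one_{\{H_t<\infty\}}\bigr],
\]
and let $\psi(t,\Phi)$ be the mean of the part of $\cW_t(\Phi)$ which comes from
bridges. Thus $\psi(t,1)=\psi(t)$.

\begin{lemma}\label{lem:annclt}
\begin{enumerate}
\item $\psi(t)-\psi(t')\to0$ as $t,t'\to\infty$ with $t-t'\in h(\Z^d)$.
\item $\psi(t,\Phi)-\psi(t)\cN(\Phi)\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Separating the last irreducible piece of a bridge gives
$\psi(t)=\sum_{j\ge0}\hat E[\zeta(t-h(Y_j))]$, where
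\[
 \zeta(t):=\sum_{\gamma\text{ irreducible}}f(\gamma)\,
 e^{-\beta(h(\gamma)-t)}\one_{\{\gamma\text{ enters level }t\}}
\]
and $h(\gamma)$ is the height of the last point of $\gamma$. As a function of $t$,
each term has integral at most $f(\gamma)$ and total variation at most
$2f(\gamma)$. So $\zeta$ is directly Riemann integrable. The support of $h(Y_1)$
generates the group $h(\Z^d)$. Hence (1) follows from the key renewal theorem, in
its arithmetic or non-arithmetic form \cite[Chapter XI]{Fel71}.

For (2), write $\psi(t,\Phi)=\hat E[\Phi(\xi_t)\eta_t]$. Here $\eta_t$ equals
$e^{-\beta(h(y)-t)}$ if the path enters level $t$ at a cut time, at the point $y$,
and $\eta_t=0$ otherwise. Let $j$ be the first index with $h(Y_j)\ge t-t^{1/4}$.
Let $\xi'$ be defined like $\xi_t$, but with the time and position of the $j$-th
cut. Then $\xi_t-\xi'\to0$ in probability, and $\xi'$ converges in law to $\cN$ by
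the central limit theorem for renewal reward processes. With probability tending to
one, $h(Y_j)\le t-t^{1/8}$. On that event, the conditional mean of $\eta_t$ given
the first $j$ pieces is $\psi(t-h(Y_j))$, which equals $\psi(t)+o(1)$ by (1).
\end{proof}

\begin{lemma}\label{lem:cond}
For every integer $m\ge1$, there is an integrable $C_m>0$, not depending on $\Phi$,
such that
\[
 \EE[\cW_t(\Phi)\mid\cF_m]-\psi(t)\cN(\Phi)C_m\longrightarrow0
 \quad\text{in }L^1(\PP)\text{ as }t\to\infty .
\]
\end{lemma}

\begin{proof}
Let $\mathcal I_m$ be the set of finite paths from $0$ whose last time is their
first cut time with height at least $m$. For $\gamma\in\mathcal I_m$ put
$c_\gamma:=\EE[w_\beta(\gamma)\mid\cF_m]$. Let $t>m$. A path which enters level $t$
either belongs to $\mathcal I_m$, or is uniquely the concatenation of some
$\gamma\in\mathcal I_m$ with $h(\gamma)<t$ and a bridge. That bridge uses only
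heights at least $h(\gamma)$, so its weight is independent of $\cF_m$ and of
$w(\gamma)$. In particular,
\[
 1\gtrsim\EE[\cW_t(1)]\ge\sum_{\gamma\in\mathcal I_m,\ h(\gamma)<t}
 \EE[c_\gamma]\,\psi(t-h(\gamma)).
\]
Since $\psi\asymp1$, the variable $C_m:=\sum_{\gamma\in\mathcal I_m}c_\gamma$ is
integrable.

The paths of the first kind contribute at most
$\|\Phi\|_\infty\sum_{h(\gamma)\ge t}c_\gamma$ to the conditional expectation, and
this tends to $0$ in $L^1$. For fixed $\gamma$, the displacement and duration of
$\gamma$ are negligible on the scale $\sqrt t$. So by Lemma~\ref{lem:annclt}, the
paths of the second kind which begin with $\gamma$ contribute
$c_\gamma(\psi(t)\cN(\Phi)+o(1))$. They contribute at most $Cc_\gamma$ for every $t$,
and dominated convergence completes the proof.
\end{proof}

Taking expectations gives $\EE[\cW_t(\Phi)]/\EE[\cW_t(1)]\to\cN(\Phi)$. This is the
annealed central limit theorem mentioned in Theorem~\ref{thm:clt}.

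\begin{proof}[\bf Proof of Theorems~\ref{thm:main} and~\ref{thm:clt}]
The alternatives (WD) and (VSD) exclude each other. If $p_*<1+2/D$, then (VSD) holds
by Proposition~\ref{prop:vsd}. Otherwise \eqref{eq:square} holds, and we show that
it implies (WD) and the central limit theorem. Fix $p\in(1,1+2/D)$.

Changing the environment at a site $x$ affects only the paths through $x$. So it
changes $\cW_t(\Phi)$ by at most
\[
 C\|\Phi\|_\infty\,\Gamma(0,x)\sum_{t\le h(y)<t+1}\Gamma(x,y).
\]
Reveal the sites of height at least $m\ge0$ in the order used for
\eqref{eq:oneside}. By \eqref{eq:layer}, the martingale difference at $x$ is at most
$C\|\Phi\|_\infty\Gamma(0,x)$. Burkholder's inequality gives
\begin{equation}\label{eq:tail}
 \sup_{t>0}\bigl\|\cW_t(\Phi)-\EE[\cW_t(\Phi)\mid\cF_m]\bigr\|_p\lesssim
 \|\Phi\|_\infty\Bigl\|\Bigl(\sum_{h(x)\ge m}\Gamma(0,x)^2\Bigr)^{1/2}\Bigr\|_p .
\end{equation}
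By \eqref{eq:square}, the right-hand side is finite and tends to $0$ as $m\to\infty$.
Since $\EE[\cW_t(1)\mid\cF_0]\lesssim\sum_{y\in L_{\lfloor t\rfloor}}u(y)\lesssim1$,
the case $m=0$ shows that $W_t$ is bounded in $L^p$.

Lemma~\ref{lem:cond} gives $\EE[\cW_t(1)]=\psi(t)\EE[C_m]+o(1)$, and hence
\[
 \frac{\EE[\cW_t(\Phi)\mid\cF_m]}{\EE[\cW_t(1)]}\longrightarrow
 \cN(\Phi)\frac{C_m}{\EE[C_m]}\qquad\text{in }L^1 .
\]
Together with \eqref{eq:tail}, this shows that $W_t$ is Cauchy in $L^1$. Its limit
$\varphi$ has mean one, and
\begin{equation}\label{eq:limit}
 \frac{\cW_t(\Phi)}{\EE[\cW_t(1)]}\longrightarrow\cN(\Phi)\,\varphi
 \qquad\text{in }L^1 .
\end{equation}
As $p<1+2/D$ is arbitrary, $W_t\to\varphi$ in $L^p$ for all such $p$.

For $t>1$, decomposing according to the first step gives
\[
 \cW_t(1)=\sum_ew_0(e)e^{\beta h(e)}\,\cW_{t-h(e)}(1)\circ T_e .
\]
By Lemma~\ref{lem:annclt}-(1), $\EE[\cW_{t-h(e)}(1)]/\EE[\cW_t(1)]\to1$. So $\varphi$
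satisfies \eqref{eq:harm}. The event $\{\varphi=0\}$ is then invariant under shifts,
and it is null by ergodicity. This proves (WD). Dividing \eqref{eq:limit} by $W_t$
proves Theorem~\ref{thm:clt} for Lipschitz $\Phi$, and hence for bounded continuous
$\Phi$.

It remains to show that a positive integrable solution of \eqref{eq:harm} rules out
(VSD). By the Borel--Cantelli lemma, almost surely
$\varphi\circ T_x\le K(1+|x|)^{d+1}$ for all $x$, with a finite random $K$. Iterate
\eqref{eq:harm}, stopping each path when it enters level $t$ or has made
$\lceil Ct\rceil$ steps. If $C$ is large, the paths stopped for the second reason
have total tilted weight at most $e^{-t}$. Therefore
$\varphi\lesssim Kt^{d+1}(W_t+e^{-t})$ for $t\ge1$, and (VSD) fails.
\end{proof}

\begin{proof}[\bf Proof of the assertion in Remark~\ref{rem:four}]
Suppose that $p_*\ge3$. Then $\PP(B(0,y)>r)\le r^{-3}$ and
$B(0,y)\lesssim e^{\beta h(y)}$, so $\EE[B(0,y)^3]\lesssim1+|h(y)|$. By
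Lemma~\ref{lem:gamma}-(1) and (4), $\EE[W_t^3]$ grows at most polynomially. Under the
hypothesis of the remark we thus have $p_*<3$, and Proposition~\ref{prop:square}
applies. The rest of the proof is unchanged.
\end{proof}

\section{Rate functions without holding times}\label{sec:rate}

\begin{proof}[\bf Proof of Theorem~\ref{thm:rate}]
Put $\lambda:=\Lambda_a(\theta)$, which may be nonpositive here. Since
$\lambda>\lambda_*$, there is $\theta_0$ such that the weights
\[
 w_x(e):=\omega(x,e)e^{\theta_0\cdot e-\lambda}
\]
satisfy \eqref{eq:A}. In particular $\Lambda_a(\theta_0)<\lambda$, so
$\theta\ne\theta_0$. Let $\ell$ be the positive multiple of $\theta-\theta_0$ with
$\max_i|\ell_i|=1$. Theorem~\ref{thm:main} applies to these weights, with
$e_\lambda(t)$ standing for the total weight of the paths from $0$ which enter level
$t$.

The functions $s\mapsto\Lambda_a(\theta_0+s\ell)$ and
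$s\mapsto\Lambda_q(\theta_0+s\ell)$ are convex, are less than $\lambda$ at $s=0$, and
tend to infinity. So they cross $\lambda$ at unique points $0<s_a\le s_q$, and
$\theta=\theta_0+s_a\ell$. Consider, for $s>0$, the series
\[
 R(s):=\sum_{n\ge0}e^{-\lambda n}E_\omega\bigl[e^{(\theta_0+s\ell)\cdot X_n}\bigr]
 \asymp1+\sum_{n\ge1}e^{sn}e_\lambda(n).
\]
The comparison follows by grouping the paths according to the layer of their last
point. The mean of $R(s)$ is finite for $s<s_a$ and infinite for $s>s_a$. So
$s_a=\beta$ by Lemma~\ref{lem:beta}, that is,
\begin{equation}\label{eq:crit}
 \Lambda_a(\theta_0+\beta\ell)=\lambda .
\end{equation}
Likewise, $R(s)$ is almost surely finite for $s<s_q$ and infinite for $s>s_q$. Hence
(VSD) holds if and only if $s_q>\beta$, which means $\Lambda_q(\theta)<\lambda$. Since
$w_0(e)e^{\beta h(e)}=\omega(0,e)e^{\theta\cdot e-\lambda}$, Theorem~\ref{thm:main}
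gives the equivalence of (2) and (3).

Let $\tau$ be the length of an irreducible bridge. By
Proposition~\ref{prop:renewal} and the implicit function theorem, for small
$\eta\in\R^d$ there is a smooth function $\lambda(\eta)$ with $\lambda(0)=\lambda$ and
\[
 \hat E\bigl[e^{\eta\cdot Y_1-(\lambda(\eta)-\lambda)\tau}\bigr]=1 .
\]
The weights built from $(\theta_0+\eta,\lambda(\eta))$ still satisfy \eqref{eq:A}. For
these weights, the mean $\beta$-tilted weights of the irreducible bridges sum to one,
so their annealed exponent in the direction $\ell$ is again $\beta$. Then
\eqref{eq:crit}, applied to them, reads $\Lambda_a(\theta+\eta)=\lambda(\eta)$. Thus
$x=\nabla\Lambda_a(\theta)$ exists, and $I_a(x)=\theta\cdot x-\Lambda_a(\theta)$.

If (1) holds, then $\Lambda_q(\theta)\ge\theta\cdot x-I_q(x)=\Lambda_a(\theta)$, which
is (2). If (2) holds, then the convex function $\Lambda_q$ touches $\Lambda_a$ from
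below at $\theta$, so its gradient there is also $x$. Therefore
$I_q(x)=\theta\cdot x-\Lambda_q(\theta)=I_a(x)$.
\end{proof}

\end{document}
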